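# $L^p$-improving bounds for Radon-like transforms of every dimension and codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tao and Wright determined, up to endpoints, the local $L^p\to L^q$ bounds for averages over curves. We do this for averages over submanifolds of any dimension, and more generally for multilinear forms built from arbitrary smooth submersions. Up to its boundary, the region of exponents is determined by testing on polynomial images of a cube. For real-analytic data it is given by a formula in orders of vanishing. On graded nilpotent groups it is a rational polytope determined by Lie brackets. The proof is an entropy argument that replaces arbitrary functions by semialgebraic sets of bounded complexity.

## 1. Introduction

Let $\pi_1,\dots,\pi_m$ be smooth submersions from a neighbourhood of $0\in\mathbb R^n$ to $\mathbb R^{n_j}$, where $1\le n_j\le n$. We say that $\theta\in[0,\infty)^m$ is of *strong type* if there are a neighbourhood $U$ of $0$ and a constant $C$ such that

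$$\int_U\prod_{j=1}^m f_j(\pi_jx)^{\theta_j}\,dx\le C\prod_{j=1}^m\Big(\int f_j\Big)^{\theta_j}\tag{1}$$

for all measurable $f_j\ge0$. It is of *restricted weak type* if (1) holds for indicator functions. Factors with exponent zero are omitted, and $|\theta|=\sum_j\theta_j$.

For $m=2$ and $\theta=(1/p,1-1/q)$, inequality (1) is the local $L^p\to L^q$ bound for the Radon-like transform with double fibration $(\pi_1,\pi_2)$. The problem is to find all $\theta$ for which it holds.

### Previous results

For $m=2$, Christ, Nagel, Stein and Wainger [CNSW] showed that some bound with $q>p$ holds exactly under a Hörmander bracket condition. The sharp exponents have been found in the following main settings.

* **One-dimensional fibres.** After work of Christ [C1] and Seeger [Se], Tao and Wright [TW] found the exponents up to endpoints for $m=2$ and $n_j=n-1$. Their answer is a Newton polytope of Lie brackets. Stovall [St] treated all $m$. Endpoints in the polynomial case are due to Christ, Dendrinos, Stovall and Street [CDSS].
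* **Bounds that do not use curvature.** Linear maps were treated by Bennett, Carbery, Christ and Tao [BCCT]. Bennett, Bez, Buschenhenke, Cowling and Flock [BBBCF] showed that the scale-invariant linear inequalities survive nonlinear perturbation.
* **One scaling line.** For polynomial incidence relations, Gressman [G2] gave a necessary and sufficient testing condition on a particular scaling line. He also characterized the operators having the best bounds that the dimensions allow [G3, G4].
* **Special families.** These include Gressman's generalized $k$-plane transforms [G1], the starting point of this paper, and certain projections of the Heisenberg group [HS, H].

Christ [C2, §2.1] poses the general problem and notes that it is unclear even how to describe a natural family of test sets. In [C2, §13] he discusses semialgebraic sets of bounded complexity as candidates. The case of higher-dimensional fibres is still described as open in the 2026 paper [H].

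### Results

Let $I=[0,1]$. For a smooth map $F:I^n\to\mathbb R^d$ with $d\le n$, let $J(F)$ be the largest absolute value on $I^n$ of a $d\times d$ minor of $DF$. For an integer $r\ge1$, say that $\theta$ *satisfies $(J_r)$* if there are a neighbourhood $U$ of $0$ and a constant $C$ such that

$$J(\phi)\le C\prod_{j}J(\pi_j\circ\phi)^{\theta_j}\quad\text{for every polynomial }\phi:I^n\to U\text{ of degree at most }r.$$

This is an inequality on a finite-dimensional space. Put

$$\mathcal K=\{\theta:\ \kappa\theta\text{ satisfies }(J_r)\text{ for all }r\ge1\text{ and }0<\kappa<1\}.$$

Condition $(J_r)$ persists when exponents are decreased, so $\mathcal K$ is closed.

**Theorem 1.** *Let the $\pi_j$ be arbitrary smooth submersions.*

(a) *If $\theta$ satisfies $(J_r)$, then $\kappa\theta$ is of strong type whenever $0<\kappa<r/(r+n+1+|\theta|)$.*

(b) *If $\theta$ is of restricted weak type, then $\theta\in\mathcal K$.*

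*Hence (1) holds at $\kappa\theta$ for all $\theta\in\mathcal K$ and $0<\kappa<1$, and in particular throughout the interior of $\mathcal K$. Outside $\mathcal K$ it fails even for indicator functions.*

The main step is the following reduction. A semialgebraic set has *complexity at most $N$* if it is a Boolean combination of at most $N$ polynomial inequalities of degree at most $N$, with arbitrary real coefficients.

**Theorem 2.** *Let $Q$ be a sufficiently small closed cube centred at $0$. Suppose that for every $N$ there is $C_N$ such that*

$$\Big|Q\cap\bigcap_j\pi_j^{-1}(A_j)\Big|\le C_N\prod_j|A_j|^{\theta_j}\tag{2}$$

*for all semialgebraic sets $A_j$ of complexity at most $N$. Then (1) holds on $Q$ with exponents $\kappa\theta$, for every $0<\kappa<1$.*

For analytic maps the criterion is algebraic. An *arc* is a polynomial map $\Phi:\mathbb R\times\mathbb R^n\to\mathbb R^n$ with $\Phi(0,u)=0$ and $\det D_u\Phi\not\equiv0$. Let $a(\Phi)$ be the order of vanishing in $t$ of $\det D_u\Phi(t,u)$. Let $a_j(\Phi)$ be the least order of vanishing in $t$ of an $n_j\times n_j$ minor of $D_u(\pi_j\circ\Phi)$. Orders are taken at $t=0$, with $u$ an indeterminate.

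**Theorem 3.** *If the $\pi_j$ are real-analytic, then*

$$\mathcal K=\Big\{\theta:\ \sum_j\theta_j\,a_j(\Phi)\le a(\Phi)\text{ for every arc }\Phi\Big\}.$$

Now let $G$ be a simply connected nilpotent group with graded Lie algebra $\mathfrak g=\bigoplus_{k\ge1}\mathfrak g_k$. Let $\mathfrak h_j$ be proper graded subalgebras, not necessarily ideals, and let $\pi_j:G\to G/\exp\mathfrak h_j$ be the quotient maps. A *filtration* is a chain of subspaces $0=F_0\subset F_1\subset\cdots$ with union $\mathfrak g$ and $[F_b,F_c]\subset F_{b+c}$. For a subspace $V\subset\mathfrak g$, put

$$w_F(V)=\sum_{b\ge0}\dim\big(V/(V\cap F_b)\big).$$

**Theorem 4.** *In this setting $\mathcal K$ is a rational polytope. It consists of the $\theta$ such that*

$$(|\theta|-1)\,w_F(\mathfrak g)\le\sum_j\theta_j\,w_F(\mathfrak h_j)\quad\text{for every filtration }F.\tag{3}$$

*Suppose the $\mathfrak h_j$ generate $\mathfrak g$. Given bases $(X_{j,i})_i$ of the $\mathfrak h_j$ and weights $x_{j,i}\ge0$, let $\mathcal N(x)$ be the least total weight of a basis of $\mathfrak g$ chosen from the $X_{j,i}$ and their iterated brackets. Then (3) is equivalent to*

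$$(|\theta|-1)\,\mathcal N(x)\le\sum_{j,i}\theta_jx_{j,i}\quad\text{for all choices of bases and weights}.\tag{4}$$

Condition (4) is the Newton polytope condition of [TW, St], imposed for every choice of bases. Section 8 applies Theorem 4 to all quadratic surfaces, to translation-invariant monomial surfaces, and to the operators of [G1].

We prove no endpoint estimates, and we do not know whether $\mathcal K$ is always a polytope. Section 8 shows that two features of Theorem 1 are unavoidable. Restricted weak type can fail on the boundary of $\mathcal K$, even for polynomial maps. Also, for smooth maps $\mathcal K$ is not determined by the Taylor series at $0$, even under the Hörmander condition. So, unlike for curves, no general criterion in terms of brackets at the base point can exist.

### Method

We perform the two-ends reduction of Wolff [W] and Tao–Wright over all semialgebraic sets of a fixed complexity, and repeat it while its exponent increases from $0$ to $1$. The non-concentration obtained at each stage passes to every projection. Summing over the stages bounds the entropy of each projection by an average of quantities controlled by (2).

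Several ingredients are borrowed. The entropy form of (1) is due to Carlen and Cordero-Erausquin [CC]. The selection of sets resembles the maximal-density selections of Wang and Zahl [WZ], and the resampling step is the copy construction of Zhang and Yeung [ZY]. Quantifier elimination and Yomdin–Gromov parametrization were combined in a related setting by Katz and Rogers [KR].

## 2. Semialgebraic preliminaries

Complete $\pi_j$ to a chart at $0$ and cut off its nonlinear part. This lets us assume that $\pi_j$ consists of the first $n_j$ coordinates of a diffeomorphism $\Psi_j$ of $\mathbb R^n$. In Theorem 2, "sufficiently small" means that this modification does not affect $Q$. Once $Q$ is chosen, affine changes of variables give

$$Q=I^n,\qquad\Psi_j(I^n)\subset[0,\tfrac12]^n.\tag{5}$$

A set $E$ *cuts* $P$ if $P$ meets both $E$ and its complement. We write $E^\lambda$ for the closed $\lambda$-neighbourhood of $E$. We use three standard facts.

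**(T) Tarski–Seidenberg** [BPR]. A set defined by a first-order formula of bounded length, involving polynomials of bounded degree, has bounded complexity.

**(C) Cylindrical decomposition** [BPR, CEGS]. Given $K$ subsets of $\mathbb R^d$ of complexity at most $N$, there is a partition of $\mathbb R^d$ into at most $C(d,N)K^{c_0(d)}$ connected cells, none of which is cut by these sets. Each cell has complexity bounded in terms of $d$ and $N$.

**(Y) Yomdin–Gromov** [Gr, B]. A compact subset of $I^d$ of complexity at most $N$ and dimension at most $k$ is the union of at most $C(d,N,r)$ images of $I^k$ under maps of $C^r$ norm at most $1$.

The boundary of a semialgebraic subset of $\mathbb R^d$ has dimension less than $d$. So for $A$ of bounded complexity in a fixed ball, (Y) gives

$$|A^\lambda|\le|A|+C\lambda\qquad(0<\lambda\le2).\tag{6}$$

The point of the next lemma is that $N_1$ depends neither on $N$ nor on the diffeomorphisms.

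**Lemma 5.** *For $0<\epsilon\le1$ there is $N_1=N_1(n,\epsilon)$ with the following property. Fix $N$ and finitely many diffeomorphisms of $\mathbb R^n$. Let $E_1,\dots,E_K$ be images, under these diffeomorphisms, of subsets of $I^n$ of complexity at most $N$. For $0<\lambda\le1$, there is a partition of $I^n$ into at most $CK^{c_0(n)+1}\lambda^{-\epsilon}$ sets of complexity at most $N_1$, such that the parts cut by some $E_k$ have total measure at most $\lambda$. The constant $C$ is independent of $K$, $\lambda$ and the sets.*

*Proof.* Put $c_0=c_0(n)$ and $r=\lceil c_0n/\epsilon\rceil$. By (Y), each $\partial E_k$ is a union of $O(1)$ images of $I^{n-1}$ under maps of bounded $C^r$ norm. Divide $I^{n-1}$ into cubes of side $h$. On each cube, each map is within $Ch^r$ of a polynomial of degree less than $r$.

The $Ch^r$-neighbourhoods of these polynomial images are $O(Kh^{-n})$ sets. By (T), their complexity is bounded in terms of $n$ and $r$ alone. They cover $\bigcup_k\partial E_k$ and lie in its $2Ch^r$-neighbourhood, which has measure $O(Kh^r)$. Choose $h\approx(\lambda/K)^{1/r}$ so that this measure is at most $\lambda$.

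Apply (C) to these sets and $I^n$. The number of cells is $O((Kh^{-n})^{c_0})=O(K^{c_0+1}\lambda^{-\epsilon})$. A cell cut by $E_k$ is connected, so it meets $\partial E_k$ and lies in one of the neighbourhoods. ∎

## 3. Tame families

We need a class of functions that is closed under pushforward, pullback and division.

Consider a family of Borel functions $f:I^d\to[0,\infty)$, each labelled with a number $H\ge2$ called its *height*. The family is *tame* if $f\le H^{O(1)}$ uniformly, and for every $\epsilon>0$ there are $N$ and $C$ such that the following holds. For each $f$, each $0<\rho\le1$ and each $0<\lambda\le1/H$, there is a partition of $I^d$ into at most $C\rho^{-C}\lambda^{-\epsilon}$ sets of complexity at most $N$ such that

$$\sup_Pf\le(1+\rho)\inf_Pf+\lambda\tag{7}$$

on every part $P$, except for *bad* parts of total measure at most $\lambda$.

Increasing the heights preserves tameness. Given such a partition, define $f^+=\sum_P(\sup_Pf)1_P$. Then

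$$f\le f^+,\qquad\int f^+\le(1+\rho)\int f+\lambda(1+\sup f).\tag{8}$$

Functions are extended by zero outside their cubes.

**Lemma 6.** *Indicators of sets of bounded complexity form a tame family, as does a fixed smooth positive function. The following operations preserve tameness:*

1. *sums and products of two functions of the same height, multiplication by constants in $[0,H^{O(1)}]$, and taking a fixed real power when $f\ge H^{-O(1)}$;*
2. *adding dummy variables, and forming $(y,w)\mapsto f(y\pm\delta w)$ on $I^{2d}$, uniformly in $0<\delta\le1$;*
3. *integrating out a variable;*
4. *for $d=n$, composing with a fixed diffeomorphism $\Gamma$ of $\mathbb R^n$.*

*Moreover, for tame families on $I^n$ one may always take $N=N_0(n,\epsilon)$, independently of the family.*

*Proof.* The first assertion is clear: for the smooth function, use cubes of side comparable to $\rho$.

For the operations, start with partitions having parameters $\rho'=\rho/B$ and $\lambda'=\lambda^B$, where $B$ is a large constant independent of $\epsilon$. Since $2\le H\le1/\lambda$, it suffices to obtain (7) with factor $1+O(\rho')$, and with additive error and bad measure $O(H^{O(1)}\sqrt{\lambda'})$. Since $\epsilon$ is arbitrary, we may raise the number of parts to any power independent of $\epsilon$.

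*Operation 1.* For sums and products, take the common refinement. For constant multiples and powers, keep the partition. In the last case, use $\sup_Pf\le(1+\rho')(1+H^{O(1)}\lambda')\inf_Pf$ on good parts.

*Operation 2.* Pull back the partition, adding one part on which the function vanishes. By Fubini's theorem the bad measure does not increase.

*Operation 3.* Let $P_1,\dots,P_K$ be the partition for $f(y,z)$, where $z\in I$. Put $m_k(y)=|\{z:(y,z)\in P_k\}|$. Each fibre is a bounded union of intervals, so by (T) the sublevel sets of $m_k$ have bounded complexity. Apply (C) to the cube and the sets

$$\{m_k\le(1+\rho')^l\lambda'/K\},\qquad 1\le k\le K,\quad 0\le l\le C\log(2K/\lambda')/\rho'.$$

The number of cells is acceptable. For $y,y'$ in the same cell,

$$m_k(y)\le(1+\rho')m_k(y')+\lambda'/K.$$

Let $b$ be the sum of the $m_k$ over the bad parts, so that $\int b\le\lambda'$. Declare a cell bad if $b>\sqrt{\lambda'}$ throughout it. These cells have total measure at most $\sqrt{\lambda'}$. On any other cell $b\le3\sqrt{\lambda'}$, and summing (7) over the good $P_k$ gives

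$$\int f(y,z)\,dz\le(1+\rho')^2\int f(y',z)\,dz+O(H^{O(1)}\sqrt{\lambda'}).$$

*Operation 4.* Fix the desired $\epsilon\le1$. Choose the partition $P_1,\dots,P_K$ for $f$ with an exponent so small that $K^{c_0(n)+1}\le C\rho^{-C}\lambda^{-\epsilon/2}$. Apply Lemma 5 to the sets $\Gamma^{-1}(P_k)$, with parameters $\epsilon/2$ and $\lambda/2$. An uncut part lies in one $\Gamma^{-1}(P_k)$ or outside $\Gamma^{-1}(I^n)$. Declare a part bad if it is cut or lies in the preimage of a bad part. The bad measure is at most $\lambda/2+O(\lambda')\le\lambda$.

The new parts have complexity at most $N_1(n,\epsilon/2)$. Taking $\Gamma$ to be the identity proves the last assertion. ∎

Assume (5) and let $0<\delta\le1/2$. For $g$ on $I^{n_j}$, define

$$S_jg(x)=\int_{I^{n_j}}g(\pi_jx+\delta w)\,dw\qquad(x\in I^n).$$

The adjoint operator is

$$S_j^*f(y)=\int_{I^{n_j}}\int_{I^{n-n_j}}\frac{f}{|\det D\Psi_j|}\big(\Psi_j^{-1}(y-\delta w,z)\big)\,dz\,dw.$$

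If $X$ has density $f$, and $W$ is independent and uniform on $I^{n_j}$, then $S_j^*f$ is the density of $\pi_jX+\delta W$. Both operators are bounded on $L^\infty$ and, by Lemma 6, preserve tameness, uniformly in $\delta$.

## 4. Proof of Theorem 2

For a random vector $V$ with density $\mu$ on a unit cube, put $D(V)=\int\mu\log\mu\ge0$. Gibbs' inequality states that

$$\mathbb E\log g(V)\le D(V)+\log\int g.\tag{9}$$

We write $D(V\mid\omega)$ for the average of $D$ over the conditional laws, $\mathbf H$ for Shannon entropy, and $\mathbf I$ for mutual information. Say that $\omega'$ *refines* $\omega$ if $\omega$ is a function of $\omega'$. In that case

$$D(V\mid\omega')-D(V\mid\omega)=\mathbf I(V;\omega'\mid\omega).$$

Assume (2) and (5). Let $X$ have a bounded density on $I^n$. Put $Y_j=\pi_jX+\delta W_j$, where $W_j$ is uniform on $I^{n_j}$ and independent of $X$. We shall prove that

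$$\kappa\sum_j\theta_jD(Y_j)\le D(X)+C,\tag{10}$$

with $C$ independent of $X$ and $\delta$.

Fix $0<\epsilon<\eta\le1/2$. Let $N_0=N_0(n,\epsilon)$, enlarged if necessary so that cubes have complexity at most $N_0$. Set

$$\tau_i=(1-\eta)^i,\qquad s_i=1-\tau_i.$$

Constants $C$ may depend on $\epsilon$, $\eta$ and the data in (2). They do not depend on $X$, $\delta$ or the stage $i$.

### Step 1. A sequence of optimal descriptions

A *description* of $X$ is a pair $(\omega,M)$. Here $\omega$ is a finite-valued random variable, jointly distributed with $X$. The set $M=M(\omega)\subset I^n$ has positive measure and complexity at most $N_0$, and contains $X$ almost surely. Put $L(M)=\mathbb E\log(1/|M|)$. By (9),

$$0\le L(M)\le D(X\mid\omega).$$

Start with $\omega_0$ constant and $M_0=I^n$. For $i\ge1$, choose $(\omega_i,M_i)$ to minimize

$$D(X\mid\omega)-s_iL(M)$$

to within $2^{-i}$, among all descriptions in which $\omega$ refines $\omega_{i-1}$. The infimum is over all joint laws extending that of $(X,\omega_{i-1})$. We take the $W_j$ to be independent of $X$ and this whole sequence.

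Write $L_i=L(M_i)$ and $R_i=D(X\mid\omega_i)-L_i\ge0$. Comparison with $(\omega_{i-1},M_{i-1})$ gives

$$\tau_i(L_i-L_{i-1})\le R_{i-1}-R_i+2^{-i}.$$

We have $L_0=0$, $R_0=D(X)$ and $\tau_i-\tau_{i+1}=\eta\tau_i$. Summation by parts therefore yields

$$\eta\sum_{i\ge1}\tau_iL_i\le D(X)+1.\tag{11}$$

### Step 2. Non-concentration

**Lemma 7.** *Let $i\ge1$, and let $\omega'$ be finite-valued and refine $\omega_i$. For each value of $\omega'$, let $h\ge0$ be constant on the parts of a partition of $I^n$ into $K$ sets of complexity at most $N_0$, with $\int h\le V$. Here $h,K,V$ depend on $\omega'$, and $h(X)>0$ almost surely. Then*

$$s_i\big(\mathbb E\log h(X)-L_i\big)\le\mathbf I(X;\omega'\mid\omega_i)+s_i\,\mathbb E\log V+\tau_i\,\mathbb E\log K+2^{-i}.$$

*Proof.* Let $P$ be the part containing $X$. It has positive measure almost surely, so $((\omega',P),P)$ is a competitor at stage $i$. Put $E=\mathbf H(P\mid\omega')\le\mathbb E\log K$. Then

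$$D(X\mid\omega',P)=D(X\mid\omega_i)+\mathbf I(X;\omega'\mid\omega_i)+E.$$

For each value of $\omega'$, the numbers $V^{-1}\int_Ph$ sum to at most $1$. The discrete Gibbs inequality gives

$$L(P)\ge E+\mathbb E\log h(X)-\mathbb E\log V.$$

Insert both relations into

$$D(X\mid\omega_i)-s_iL_i\le D(X\mid\omega',P)-s_iL(P)+2^{-i}.$$

The coefficient of $E$ is $1-s_i=\tau_i$, and the lemma follows. ∎

### Step 3. Non-concentration passes to projections

For $M\subset I^n$ of positive measure, define

$$\nu_M=\frac{1_M}{|M|},\qquad\sigma_{j,i}^M=S_j^*\nu_M+2^{-i},\qquad\ell_{j,i}=\mathbb E\log\sigma_{j,i}^{M_i}(Y_j).$$

On $I^{n_j}$ we have $2^{-i}\le\sigma^M_{j,i}\le C/|M|$ and $\int\sigma^M_{j,i}=1+2^{-i}$. In this step and the next, fix $j$, omit it from the notation, and put $d=n_j$.

Let $i\ge1$. Let $(\omega^*,M^*)$ be any description refining $\omega_i$, with $W$ independent of $(X,\omega^*)$. Put $\ell^*=\mathbb E\log\sigma_{i+1}^{M^*}(Y)$. We claim that

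$$s_i(\ell^*-\ell_i)\le\mathbf I(Y;\omega^*\mid\omega_i)+e_i,\tag{12}$$

where

$$e_i=2\epsilon\tau_i\big(L_i+L(M^*)\big)+Ci\tau_i.$$

Draw $\omega'$ from the conditional law of $\omega^*$ given $(Y,\omega_i)$, conditionally independently of $(X,W)$. Then $\omega'$ refines $\omega_i$, and $(Y,\omega')$ has the law of $(Y,\omega^*)$. Put

$$M'=M^*(\omega'),\qquad g=\sigma_{i+1}^{M'}/\sigma_i^{M_i},\qquad h=\nu_{M_i}\,Sg.$$

Both $g$ and $h$ are determined by $\omega'$. We have $\mathbb E\log g(Y)=\ell^*-\ell_i$ and

$$\int h=\int g\,S^*\nu_{M_i}\le\int\sigma_{i+1}^{M'}\le1+2^{-i}.$$

By Lemma 6, all functions $h$ of this form constitute one tame family, with heights $H=2^i/(|M_i||M'|)$. Also $h\le CH$. Apply (8) with $\rho=2^{-i}$ and $\lambda=H^{-2}$. By the last assertion of Lemma 6, the majorant $h^+$ uses $K$ parts of complexity at most $N_0$, and

$$\int h^+\le1+C2^{-i},\qquad\log K\le2\epsilon\log\frac1{|M_i||M'|}+Ci.$$

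Since $\mathbb E\log h(X)=L_i+\mathbb E\log Sg(X)$ and $2^{-i}\le\tau_i$, Lemma 7 applied to $h^+$ gives

$$s_i\,\mathbb E\log Sg(X)\le\mathbf I(X;\omega'\mid\omega_i)+e_i.$$

Next apply (9) to $W$, conditionally on $(X,\omega')$. As $W$ is uniform given $(X,\omega_i)$, this gives

$$\mathbb E\log g(Y)\le\mathbb E\log Sg(X)+\mathbf I(W;\omega'\mid X,\omega_i).$$

Finally, the chain rule and the construction of $\omega'$ give

$$\mathbf I(X;\omega'\mid\omega_i)+\mathbf I(W;\omega'\mid X,\omega_i)=\mathbf I(X,W;\omega'\mid\omega_i)=\mathbf I(Y;\omega^*\mid\omega_i).$$

The last three displays and $s_i\le1$ prove (12).

### Step 4. Summing over the stages

Put $\Delta_i=D(Y\mid\omega_i)-\ell_i$ and $\Delta^*=D(Y\mid\omega^*)-\ell^*$. Then (12) reads

$$\Delta_i-\Delta^*\le\tau_i(\ell^*-\ell_i)+e_i.$$

This also holds for $i=0$ with $e_0=0$, because $\tau_0=1$ and mutual information is nonnegative.

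Fix a large integer $T$. For $0\le i<T$, use this inequality with $(\omega^*,M^*)=(\omega_{i+1},M_{i+1})$. For $i=T$, let $M^*$ be the dyadic cube of side $2^{-T}$ containing $X$, and let $\omega^*=(\omega_T,M^*)$. Summing gives

$$D(Y)\le\eta\sum_{i=1}^T\tau_{i-1}\ell_i+\tau_T\ell^*+\Delta^*+\sum_{i=1}^Te_i,$$

where the stars now refer to this last description.

Keep $\delta$ fixed and let $T\to\infty$. We have $\ell^*\le\log(\delta^{-d}+1)$ and $D(Y\mid\omega^*)\le d\log(1/\delta)$. Moreover $\sigma_{T+1}^{M^*}(Y)\ge\delta^{-d}$ unless $W$ is within $C2^{-T}/\delta$ of $\partial I^d$. That event has probability $O(2^{-T}/\delta)$, and on it $\sigma_{T+1}^{M^*}(Y)\ge2^{-T-1}$. Hence $\tau_T\ell^*+\Delta^*\le o(1)$.

By (11), $\tau_i\le2\tau_{i+1}$ and $L(M^*)=nT\log2$, we have $\sum e_i\le6\epsilon\eta^{-1}D(X)+C$. Restoring the index $j$, we obtain

$$D(Y_j)\le\eta\sum_{i=1}^T\tau_{i-1}\ell_{j,i}+\frac{6\epsilon}{\eta}D(X)+C+o(1).\tag{13}$$

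### Step 5. Using the testing hypothesis

Let $i\ge1$ and $H=2^i/|M_i|$. Write $S_j\sigma_{j,i}^{M_i}=G_j\circ\pi_j$, where

$$G_j(y)=\int_{I^{n_j}}\sigma_{j,i}^{M_i}(y+\delta w)\,dw.$$

The $G_j$ are tame with height $H$, and satisfy $G_j\le CH$ and $\int G_j\le2$. By (8) with $\rho=1$ and $\lambda=1/H$,

$$G_j\le\sum_kc_{jk}1_{P_{jk}},\qquad\sum_kc_{jk}|P_{jk}|\le C,$$

with at most $CH^\epsilon$ disjoint sets $P_{jk}$ of bounded complexity. Put $h=\prod_j(G_j\circ\pi_j)^{\theta_j}$. Hypothesis (2) gives

$$\int_{I^n}h\le C\sum_{k_1,\dots,k_m}\prod_j\big(c_{jk_j}|P_{jk_j}|\big)^{\theta_j}\le CH^{m\epsilon}.$$

Since $G_j\circ\pi_j\ge2^{-i}$ on $I^n$, the functions $h$ are tame. Take $\rho=1$ and $\lambda=H^{-1-|\theta|}$ in (8). The majorant has integral at most $CH^{m\epsilon}$ and uses at most $CH^{(1+|\theta|)\epsilon}$ parts of complexity at most $N_0$.

Apply Jensen's inequality in each $W_j$, and then Lemma 7 with $\omega'=\omega_i$. Since $s_i\ge\eta$,

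$$\sum_j\theta_j\ell_{j,i}\le\mathbb E\log h(X)\le\Big(1+\frac{(m+1+|\theta|)\epsilon}{\eta}\Big)L_i+Ci.\tag{14}$$

### Step 6. Conclusion

Combine (11), (13) and (14), and let $T\to\infty$. This gives

$$\sum_j\theta_jD(Y_j)\le\Big(\frac{1+(m+1+|\theta|)\epsilon/\eta}{1-\eta}+\frac{6|\theta|\epsilon}{\eta}\Big)D(X)+C.$$

Choose first $\eta$ and then $\epsilon$ so small that the coefficient is at most $1/\kappa$. This proves (10).

Let $f_j$ be positive and continuous on $I^{n_j}$, and put $F=\prod_j(f_j\circ\pi_j)^{\kappa\theta_j}$. Apply (9) to each $Y_j$, use (10), and let $\delta\to0$. We obtain

$$\mathbb E\log F(X)-D(X)\le C+\sum_j\kappa\theta_j\log\int f_j.$$

If $X$ has density $F/\int F$, the left side equals $\log\int F$. This is (1) with exponents $\kappa\theta$. General $f_j$ follow by approximation in $L^1$ and almost everywhere, and Fatou's lemma, since submersions pull null sets back to null sets. ∎

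## 5. Proof of Theorem 1

The following lemma is in the spirit of Yomdin's quantitative Sard theorem.

**Lemma 8.** *Let $d\le n$. For polynomials $P:I^n\to\mathbb R^d$ of bounded degree, $|P(I^n)|\approx J(P)$. If $F$ ranges over a bounded subset of $C^\infty(I^n,\mathbb R^d)$, then for $\epsilon>0$ and $0<\lambda\le1$,*

$$|F(I^n)^\lambda|\gtrsim_\epsilon\lambda^\epsilon J(F),\qquad|F(I^n)|\lesssim_\epsilon\lambda^{-\epsilon}\big(J(F)+\lambda\big).$$

*Proof.* Restrict $P$ to a coordinate $d$-plane on which its Jacobian determinant attains the absolute value $J(P)$. By equivalence of norms on polynomials, the absolute Jacobian has integral $\gtrsim J(P)$. Bézout's theorem bounds the number of nondegenerate preimages of a point. The area formula then gives $|P(I^n)|\gtrsim J(P)$.

Conversely, let $\Sigma\subset I^n$ consist of the lexicographically least point of each fibre of $P$. It has bounded complexity by (T), and dimension at most $d$ because $P$ is injective on it. By (Y), $\overline\Sigma$ is covered by $O(1)$ maps $\psi:I^d\to I^n$ of bounded $C^1$ norm. The Cauchy–Binet formula gives $|\det D(P\circ\psi)|\lesssim J(P)$. Hence $|P(I^n)|=|P(\Sigma)|\lesssim J(P)$.

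For smooth $F$, fix an integer $k\ge n/\epsilon$. Choose $h\approx\lambda^{1/k}$ so that, on any cube $B\subset I^n$ of side $h$, the degree $k$ Taylor polynomial $P$ at any point of $B$ is within $\lambda$ of $F$ in $C^1(B)$. Expanding at a point where $J(F)$ is attained gives

$$|F(I^n)^\lambda|\ge|P(B)|\gtrsim h^dJ(F).$$

For every $B$, (6) gives $|F(B)|\le|P(B)|+C\lambda\lesssim J(F)+\lambda$. Sum this over $O(h^{-n})$ cubes. ∎

**Proof of (b).** Take $U$ small. The maps $\pi_j\circ\phi$, for polynomials $\phi:I^n\to U$ of degree at most $r$, form a bounded set in $C^\infty$. Expanding $\det D(\Psi_j\circ\phi)$ in minors shows that

$$J(\phi)\lesssim J(\pi_j\circ\phi).\tag{15}$$

We may assume $J(\phi)>0$. Apply the restricted weak-type inequality to the sets $\pi_j\phi(I^n)$. Lemma 8, with $\lambda=\min(1,J(\pi_j\circ\phi))$, gives

$$J(\phi)\lesssim|\phi(I^n)|\lesssim\prod_j|\pi_j\phi(I^n)|^{\theta_j}\lesssim\prod_jJ(\pi_j\circ\phi)^{(1-\epsilon)\theta_j}.$$

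As $r$ and $\epsilon$ are arbitrary, $\theta\in\mathcal K$.

**Proof of (a).** Take the neighbourhood $U$ in $(J_r)$ to be bounded and open. Choose a small closed cube $Q\subset U$ centred at $0$, and normalize as in (5). Put $\epsilon=1/r$.

Let $A_j\subset I^{n_j}$ have complexity at most $N$. Put $\Omega=I^n\cap\bigcap_j\pi_j^{-1}(A_j)$ and $v=|\Omega|$. By Theorem 2, it suffices to prove

$$v^{1+(n+1+|\theta|)\epsilon}\lesssim_N\prod_j|A_j|^{\theta_j}.\tag{16}$$

Since $v\lesssim|A_j|$, we may assume that $v$ is positive and small.

Apply Lemma 5 to the sets $\Psi_j^{-1}(A_j\times I^{n-n_j})$ with $\lambda=v/2$. Some uncut part $M\subset\Omega$ has $|M|\gtrsim v^{1+\epsilon}$. By (Y) and the area formula, there are a map $\psi:I^n\to\overline M$ of bounded $C^{r+1}$ norm and a point $u_0$ with $|\det D\psi(u_0)|\gtrsim v^{1+\epsilon}$.

Take a cube in $I^n$ of side $v^\epsilon$ containing $u_0$. Restrict the degree $r$ Taylor polynomial of $\psi$ at $u_0$ to this cube, and rescale the cube to $I^n$. The resulting polynomial $\phi$ satisfies

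$$J(\phi)\gtrsim v^{1+(n+1)\epsilon},$$

and its image is within $Cv^{1+\epsilon}$ of $\Omega$. For small $v$, it follows that $\phi(I^n)\subset U$ and $\pi_j\phi(I^n)\subset A_j^v$. Lemma 8 and (6) give

$$v^\epsilon J(\pi_j\circ\phi)\lesssim|A_j^{2v}|\lesssim|A_j|.$$

Inserting these two estimates into $(J_r)$ proves (16). ∎

## 6. Proof of Theorem 3

For an arc, write $\Phi_t=\Phi(t,\cdot)$. As $t\to0^+$,

$$J(\Phi_t)\approx t^{a(\Phi)},\qquad J(\pi_j\circ\Phi_t)\approx t^{a_j(\Phi)}.$$

By (15), $a_j(\Phi)\le a(\Phi)<\infty$. Substituting $\Phi_t$ into $(J_r)$ shows that every $\theta\in\mathcal K$ satisfies the stated inequalities.

Suppose $\theta\notin\mathcal K$, so that $\kappa\theta$ fails $(J_r)$ for some $r$ and some $0<\kappa<1$. Choose a rational vector $\theta'$ with $\kappa\theta\le\theta'\le\sqrt\kappa\,\theta$. In the space of polynomial maps of degree at most $r$, the set

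$$\Big\{\phi:\ J(\phi)>\prod_jJ(\pi_j\circ\phi)^{\theta_j'}\Big\}$$

accumulates at $0$. It is subanalytic near $0$, since each $J$ is a maximum over a compact cube of finitely many analytic functions.

By the curve selection lemma [Hi], a point in the closure of a subanalytic set is the endpoint of an analytic curve that otherwise lies in the set. So there is an analytic curve $\Phi_t$, with $\Phi_0=0$, lying in this set for small $t>0$. Its orders of vanishing satisfy $0<a<\infty$ and

$$a\le\sum_j\theta_j'a_j\le\sqrt\kappa\sum_j\theta_ja_j.$$

Truncating its Taylor series in $t$ at a sufficiently high order changes none of these orders. This gives an arc with $\sum_j\theta_ja_j>a$. ∎

## 7. Proof of Theorem 4

Use exponential coordinates on $G$. Let $\mathbb F=\mathbb R(u_1,\dots,u_n)$ and $\mathcal O=\mathbb F[[t]]$. For an arc $\Phi$, put

$$\xi_i=\Phi^{-1}\partial_{u_i}\Phi\in\mathfrak g\otimes\mathcal O,$$

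and let $\Lambda$ be the $\mathcal O$-span of the $\xi_i$. In the left trivialization, $D\pi_j$ is the quotient map $\mathfrak g\to\mathfrak g/\mathfrak h_j$ followed by an invertible analytic matrix. Smith normal form therefore gives

$$a(\Phi)=\operatorname{codim}\Lambda,\qquad a_j(\Phi)=\operatorname{codim}(\Lambda+\mathfrak h_j\otimes\mathcal O),\tag{17}$$

where codimension is taken over $\mathbb F$ in $\mathfrak g\otimes\mathcal O$. Also, (3) can be rewritten as

$$\sum_j\theta_j\sum_{b\ge0}\operatorname{codim}(F_b+\mathfrak h_j)\le\sum_{b\ge0}\operatorname{codim}F_b.\tag{18}$$

**Necessity.** Given a filtration, choose a basis $e_i$ and positive integers $w_i$ with $F_b=\operatorname{span}\{e_i:w_i\le b\}$. Let $\Phi=\exp Z$, where $Z=\sum_it^{w_i}u_ie_i$. Then

$$\xi_i=\sum_{k\ge0}\frac{(-\operatorname{ad}Z)^k}{(k+1)!}\,t^{w_i}e_i.$$

The operator $\operatorname{ad}Z$ is nilpotent and preserves $\bigoplus_i\mathcal Ot^{w_i}e_i$, so this module equals $\Lambda$. By (17), the inequality of Theorem 3 for this arc is (18).

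**Sufficiency.** We convert an arbitrary arc into a filtration by taking leading terms twice. Passing from a subspace to the span of its leading terms preserves codimension and inclusions, and fixes graded subspaces. Consequently it cannot decrease the codimension of the sum with a graded subspace. All these computations are finite-dimensional, because $\Lambda\supset t^{a(\Phi)}\mathfrak g\otimes\mathcal O$.

For $\xi=\sum_i\alpha_i\xi_i\in\Lambda$, put $\partial_\xi=\sum_i\alpha_i\partial_{u_i}$. This derivation preserves $\mathcal O$. The Maurer–Cartan equation

$$\partial_{u_i}\xi_k-\partial_{u_k}\xi_i+[\xi_i,\xi_k]=0$$

implies that

$$\partial_\xi\zeta-\partial_\zeta\xi+[\xi,\zeta]\in\Lambda\qquad(\xi,\zeta\in\Lambda).$$

Suppose $\xi$ and $\zeta$ have top degrees $k$ and $l$ in the grading of $\mathfrak g$. The first two terms have degree less than $k+l$. So the displayed element has degree at most $k+l$, and its component of that degree is the bracket of the two top components. Hence the module $\Lambda'$ spanned by the top components of elements of $\Lambda$ is closed under brackets.

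Now take lowest-order terms in $t$:

$$F_b=\{v\in\mathfrak g\otimes\mathbb F:\ \Lambda'\text{ contains an element }t^bv+O(t^{b+1})\}.$$

This is a filtration over $\mathbb F$, with $F_0=0$ because $\Phi(0,u)=0$. By (17) and the remark on leading terms,

$$\sum_b\operatorname{codim}F_b=a(\Phi),\qquad\sum_b\operatorname{codim}(F_b+\mathfrak h_j\otimes\mathbb F)\ge a_j(\Phi).$$

Specializing $u$ to a generic real point gives a real filtration with the same dimensions. Thus (18) implies $\sum_j\theta_ja_j(\Phi)\le a(\Phi)$, and Theorem 3 gives $\theta\in\mathcal K$.

**Polyhedrality.** Fix a basis $(e_i)$. The filtrations adapted to it correspond to the positive integer points of a rational cone. This cone is defined by $w\ge0$, and by $w_l\le w_i+w_k$ whenever $[e_i,e_k]$ has a nonzero $e_l$-component. It contains $(1,\dots,1)$, so its positive rational points are dense in it. Condition (18) becomes

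$$\sum_j\theta_j\min_{S}\sum_{i\in S}w_i\le\sum_iw_i,$$

where the $j$th minimum is over the sets $S$ for which $(e_i)_{i\in S}$ is a basis modulo $\mathfrak h_j$.

As the basis varies, only finitely many cones and families of sets $S$ occur. Subdivide each cone into rational polyhedral cones on which the minima are linear. Their extreme rays give finitely many rational inequalities defining $\mathcal K$. The choice $w=(1,\dots,1)$ gives $\sum_j\theta_jn_j\le n$, so $\mathcal K$ is bounded.

**Equivalence with (4).** We may assume $|\theta|>1$. Given $F$, choose bases of the $\mathfrak h_j$ adapted to $F$, and let $x$ be their weights. Then $\sum_ix_{j,i}=w_F(\mathfrak h_j)$ and $\mathcal N(x)\ge w_F(\mathfrak g)$. So (4) implies (3).

Conversely, given bases and positive integer weights, let $F_b$ be spanned by the generators and brackets of weight at most $b$. Then $w_F(\mathfrak g)=\mathcal N(x)$ and $w_F(\mathfrak h_j)\le\sum_ix_{j,i}$. So (3) implies (4) for these weights. Homogeneity and continuity give all weights. ∎

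**Remark 9.** Suppose $\mathfrak g$ also has a $\mathbb Z^k$-grading for which the $\mathfrak h_j$ are graded. Replacing each $F_b$ by its lexicographic leading terms gives a graded filtration. This preserves $w_F(\mathfrak g)$ and does not increase $w_F(\mathfrak h_j)$. It therefore suffices to check (3) for graded filtrations, and (4) for homogeneous bases.

## 8. Examples

In the first three examples, $\theta=(1/p,1/q')$ with $1/q'=1-1/q$. For a nonnegative vector $x$, we write $|x|$ for the sum of its entries. Each displayed condition describes the closure of the region of local $L^p\to L^q$ bounds.

### Quadratic surfaces

Let $B:\mathbb R^k\times\mathbb R^k\to\mathbb R^l$ be symmetric and bilinear, with values spanning $\mathbb R^l$. Consider convolution with the surface $(t,B(t,t))$. After quadratic changes of variables, its double fibration is

$$\pi_1(s,t,z)=(t,z+B(s,t)),\qquad\pi_2(s,t,z)=(s,z).$$

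The fields $\partial_{s_i}-B(e_i,t)\cdot\nabla_z$ and $\partial_{t_i}$ define a two-step group with bracket $B$. By (4), the condition is

$$\Big(\frac1p-\frac1q\Big)\Big(|x|+|y|+\min_S\sum_{(i,i')\in S}(x_i+y_{i'})\Big)\le\frac{|x|}p+\frac{|y|}{q'}$$

for all $x,y\in[0,\infty)^k$ and all pairs of bases $(v_i)$, $(v'_i)$ of $\mathbb R^k$. Here $S$ ranges over the sets for which $(B(v_i,v'_{i'}))_{(i,i')\in S}$ is a basis of $\mathbb R^l$. No further nondegeneracy of $B$ is needed.

### Monomial surfaces

Let $\mathcal A$ be a finite set of nonzero multiindices of length $k$ that contains the unit vectors. Assume $\mathcal A\cup\{0\}$ is closed under decreasing entries. Consider convolution with $\gamma(t)=(t^\alpha)_{\alpha\in\mathcal A}$, so that $\pi_1(z,t)=z+\gamma(t)$ and $\pi_2(z,t)=z$.

Put $E_\alpha=\partial^\alpha\gamma(t)\cdot\nabla_z$. The fibres are tangent to $X_i=\partial_{t_i}-E_{e_i}$ and $Y_i=\partial_{t_i}$ respectively. These fields generate a $\mathbb Z^k$-graded nilpotent Lie algebra whose group acts simply transitively. The nonzero brackets are the $\pm E_\alpha$ with $|\alpha|\ge2$, and each uses at least one $X$ and one $Y$. By Remark 9, the condition is

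$$\Big(\frac1p-\frac1q\Big)\Big(|x|+|y|+\sum_{\substack{\alpha\in\mathcal A\\|\alpha|\ge2}}\ \min_{\substack{0\le\beta\le\alpha\\\beta\ne0,\alpha}}\big(\beta\cdot x+(\alpha-\beta)\cdot y\big)\Big)\le\frac{|x|}p+\frac{|y|}{q'}$$

for all $x,y\in[0,\infty)^k$.

### Generalized $k$-plane transforms

Consider the operators of [G1],

$$T_{\mathcal A}f(P)=\int_{\mathbb R^k} f(t,P_1(t),\dots,P_l(t))\,dt,\qquad P_b\in\operatorname{span}\{t^\alpha:\alpha\in\mathcal A_b\}.$$

Assume each $\mathcal A_b$ is finite, nonempty and closed under decreasing entries. We do not assume the dimensionality, scaling or spanning conditions of [G1].

Let $X_i=\partial_{t_i}$, and let $Y_{\alpha,b}$ move $P_b$ in the direction $(\cdot-t)^\alpha/\alpha!$. The only nonzero brackets are $[X_i,Y_{\alpha,b}]=-Y_{\alpha-e_i,b}$. The algebra $\mathfrak h_1$ is spanned by the $Y_{\alpha,b}$ with $\alpha\ne0$, and $\mathfrak h_2$ by the $X_i$.

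These basis vectors have distinct degrees in a $\mathbb Z^{k+l}$-grading. By Remark 9, we need only consider weights satisfying $y_{\alpha-e_i,b}\le x_i+y_{\alpha,b}$. Given $x$ and $y_b=y_{0,b}$, the strongest constraint comes from the smallest choice, $y_{\alpha,b}=(y_b-\alpha\cdot x)_+$. The condition is therefore

$$\frac{|x|+|y|}{p}\le|x|+\frac1q\sum_b\sum_{\alpha\in\mathcal A_b}(y_b-\alpha\cdot x)_+\quad\text{for all }x\in[0,\infty)^k,\ y\in[0,\infty)^l.$$

### Two obstructions

Let $g$ be smooth near $0\in\mathbb R^k$, with $g(0)=0$. On $\mathbb R^k\times\mathbb R^2$, take

$$\pi_1(x,y,z)=(x,y+zg(x)),\qquad\pi_2(x,y,z)=(y,z).$$

The Hörmander condition holds as soon as $g$ has a nonzero Taylor coefficient at $0$.

Testing on $\{x\in V,\ |g(x)|\le\delta,\ |y|\le\delta,\ |z|\le c\}$, for a small neighbourhood $V$ of $0$, shows that restricted weak type requires

$$\big(\delta\,|\{x\in V:|g(x)|\le\delta\}|\big)^{1-\theta_1}\lesssim\delta^{\theta_2}.\tag{19}$$

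Conversely, suppose $|V\cap g^{-1}(E)|\lesssim|E|^\gamma$ for all measurable $E\subset\mathbb R$. Then restricted weak type holds at

$$\theta^\gamma=\Big(\frac{2\gamma}{2\gamma+1},\frac{\gamma+1}{2\gamma+1}\Big).$$

To see this, let $\Omega$ be a compact set of positive measure near $0$, and put $\alpha_j=|\Omega|/|\pi_j\Omega|$. Discard the $\pi_1$-fibres of $z$-measure less than $\alpha_1/2$. At least half of $\Omega$ remains, so some remaining $\pi_2$-fibre has measure at least $\alpha_2/2$. Thus $\pi_2\Omega$ meets, in length $\gtrsim\alpha_1$, each line in a pencil whose set of slopes has measure $\gtrsim\alpha_2^{1/\gamma}$. Polar coordinates give $|\pi_2\Omega|\gtrsim\alpha_1^2\alpha_2^{1/\gamma}$, which rearranges to the claim.

**The boundary cannot be included in general.** For $g=x_1x_2$, every $\gamma<1$ is allowed, so $(2/3,2/3)\in\mathcal K$. But the sublevel set in (19) has measure comparable to $\delta\log(1/\delta)$. So restricted weak type fails at this point.

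**The Taylor series does not determine $\mathcal K$.** On $\mathbb R^4$, the functions

$$g=(x_1^2+x_2^2+x_3^2)^2,\qquad\tilde g=\big(x_1^2+x_2^2+x_3^2-e^{-1/x_4^2}\big)^2$$

have the same Taylor series at $0$. For $g$ we may take $\gamma=3/4$, so $(3/5,7/10)\in\mathcal K$. For $\tilde g$, the sublevel set has measure $\gtrsim_V\delta^{1/2}$ in every neighbourhood $V$. Then (19) forces $\theta_2\le\frac32(1-\theta_1)$ near $(3/5,7/10)$, so that point is not in $\mathcal K$.
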